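\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\sm}{\mathsf m}
\newcommand{\sj}{\mathsf j}
\newcommand{\se}{\mathsf e}
\newcommand{\sk}{\mathsf k}
\newcommand{\sh}{\mathsf h}
\newcommand{\sd}{\mathsf d}
\newcommand{\so}{\mathsf o}
\newcommand{\sa}{\mathsf a}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\ve}{\mathbf e}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
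\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution in 3d ZK]{Soliton resolution\\ in the 3d Zakharov-Kuznetsov equation\\ with cylindrical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q53, 35B40, 35B53, 37K40}
\keywords{Zakharov-Kuznetsov equation, soliton resolution, virial identity, monotonicity, Liouville theorem}

\begin{abstract}
We study the Zakharov-Kuznetsov (ZK) equation in its original form, $u_t+\partial_{x_1}(\Delta u+u^2)=0$, $x\in\R^3$. Convergence to solitons has been known for data close to one soliton or to a sum of well separated ones. We prove that every cylindrically symmetric $H^1$ solution converges in each region $x_1>\beta t$, $\beta>0$, to a finite sum of solitons as $t\to+\infty$. No smallness or decay of the data is assumed. The proof builds on two devices: a virial functional with a truncated primitive in $x_1$, and the splitting of the ZK symbol into two Airy symbols which Farah, Holmer and Roudenko used for the instability problem in two dimensions. The first leads to a monotonicity formula for large solutions. The second leads to a Liouville theorem, which requires neither symmetry nor closeness to a soliton.
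\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the Cauchy problem for the three dimensional Zakharov-Kuznetsov equation
\begin{equation}\label{ZK}
\text{(ZK)}\qquad u_t+\partial_{x_1}(\Delta u+u^2)=0,\qquad u(0)=u_0\in H^1(\R^3),
\end{equation}
where $u$ is real valued and $x=(x_1,x')\in\R\times\R^2$. It was introduced in \cite{ZK} as a model of ion-acoustic waves in a magnetized plasma, and was derived rigorously from the Euler-Poisson system in \cite{LLS}. It extends the Korteweg-de Vries (KdV) equation to higher dimensions, but no inverse scattering theory is available for it.

The flow preserves the mass and the energy,
$$
M[u]=\int u^2\,dx,\qquad E[u]=\frac12\int|\nabla u|^2\,dx-\frac13\int u^3\,dx.
$$
The equation is invariant under translations, rotations about the $x_1$-axis, the reflection $\check u(t,x)=u(-t,-x)$, and the scaling $u\mapsto\lambda^2u(\lambda^3t,\lambda x)$. We call a function \emph{symmetric} if it depends on $x$ only through $(x_1,|x'|)$.

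Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^2$. Every positive $H^1$ solution of this equation is a translate of $Q$, see \cite{GNN,Kw}. The solitons of \eqref{ZK} are the translates of $Q_c(x-ct\ve_1)$, where $c>0$, $\ve_1=(1,0,0)$ and $Q_c(x)=cQ(\sqrt c\,x)$. By scaling and the Pohozaev identities,
\begin{equation}\label{Qc}
M[Q_c]=c^{1/2}M[Q],\qquad 6E[Q_c]=-cM[Q_c].
\end{equation}
Solitons move to the right and linear waves move to the left. The soliton resolution conjecture predicts that only solitons remain on the right, in the following sense.

\begin{definition}[Resolution into solitons]\label{D:res}
A solution $u$ resolves into solitons if there exist speeds $c_1\ge c_2\ge\dots>0$ (none, finitely many, or a sequence tending to zero) and real functions $\sigma_j(t)$ such that, as $t\to+\infty$,
$$
\sigma_j(t)/t\to c_j,\qquad |\sigma_i(t)-\sigma_j(t)|\to\infty\quad(i\ne j),
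$$
and, for every $\beta>0$ different from all the $c_j$,
\begin{equation}\label{res}
\Big\|u(t)-\sum_{c_j>\beta}Q_{c_j}(\cdot-\sigma_j(t)\ve_1)\Big\|_{H^1(x_1>\beta t)}\to0 .
\end{equation}
\end{definition}

For KdV with localized data, a result of this kind was obtained by Eckhaus and Schuur \cite{ES} through inverse scattering. Without integrability, soliton resolution is known mainly for wave-type equations with radial symmetry, see for instance \cite{DKM,JL}. For \eqref{ZK}, de Bouard \cite{deB} proved that $Q_c$ is orbitally stable. Farah, Holmer, Roudenko and Yang \cite{FHRY} proved that it is asymptotically stable, following the approach of Martel and Merle \cite{MM1} and the two dimensional work \cite{CMPS}. Their proof uses a spectral property which is checked numerically. Pilod and Valet \cite{PV} extended the result to sums of well separated solitons with distinct speeds. For large solutions, M\'endez, Mu\~noz, Poblete and Pozo \cite{MMPP} proved decay in certain regions which contain no solitons. The conjecture itself is supported by the simulations of Klein, Roudenko and Stoilov \cite{KRS}.

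We prove the conjecture for all symmetric data of finite energy.

\begin{theorem}[Soliton resolution]\label{T:main}
For every symmetric $u_0\in H^1(\R^3)$, the solution of \eqref{ZK} resolves into solitons. Moreover,
\begin{equation}\label{budget}
\sum_jM[Q_{c_j}]\le M[u_0],\qquad \sum_jE[Q_{c_j}]\le E[u_0].
\end{equation}
\end{theorem}

\begin{remark}
By \eqref{Qc} and \eqref{budget}, if $E[u_0]<0$, then at least one soliton emerges, and $c_1\ge6|E[u_0]|/M[u_0]$. The theorem makes no claim about scattering of the part of the solution which stays behind all the planes $x_1=\beta t$. Symmetry is needed for the virial identity of Section \ref{S:virial}, and we do not know how to remove it there.
\end{remark}

The solitons are identified by the following theorem, in which no symmetry is assumed.

\begin{theorem}[Liouville theorem]\label{T:Liou}
Let $U\in L^\infty(\R;H^1(\R^3))$ solve the ZK equation in the sense of distributions, and let $c>0$. Suppose that
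\begin{equation}\label{nonrad}
\lim_{|t|\to\infty}\int_{|x-ct\ve_1|>\ep|t|}U(t,x)^2\,dx=0\qquad\text{for every }\ep>0.
\end{equation}
Then $U=0$, or $U(t,x)=Q_c(x-ct\ve_1-x_0)$ for some $x_0\in\R^3$.
\end{theorem}

In contrast with the rigidity theorem of \cite{FHRY}, $U$ need not be close to a soliton, and no spectral information is used.

Our virial functional resembles one in the work of Farah, Holmer and Roudenko \cite{FHR} on the instability of solitons in the 2d cubic ZK equation, which extends \cite{MM2}. They test the solution against the $x_1$-primitive of the scaling derivative of the ground state. After truncation this functional is bounded, so its derivative has zero time average. Ours has the solution itself in place of the ground state, and the dilation in $x'$ in place of the scaling. A similar quantity is known for the KP equation \cite{TF}. For the quadratic equation in three dimensions, the outcome is that \emph{every} localized part of the solution moves on average with the speed $-6E/M$, as in \eqref{Qc}. To turn this into an estimate we compare the centers of mass and of energy, an idea due to Tao \cite{Tao} and used in interaction form by Dodson \cite{Do}. We find that the quantity $6E+\beta M$, restricted to $x_1>\beta t$, is asymptotically nonincreasing, however large the solution is. The estimate resembles that of Graf \cite{Gr} in $N$-body scattering.

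The decay estimates in \cite{FHR} rest on writing the ZK symbol as a sum of two Airy symbols, see also \cite{GH}. We use this splitting at complex frequencies. It provides paths in the level sets of the symbol which join complex frequencies to real ones, and analyticity of the Fourier transform propagates along such paths. As a result, the time derivative of a solution satisfying \eqref{nonrad}, taken in the moving frame, decays faster than any exponential in one direction, and then vanishes. Irreducibility of Fermi surfaces is used in a related way to exclude embedded eigenvalues in \cite{KV}.

Here is the plan of the paper. Section \ref{S:back} recalls the Cauchy theory and the local conservation laws. Section \ref{S:virial} contains the virial estimates, and Section \ref{S:mono} the monotonicity formula. Sections \ref{S:decay} and \ref{S:Liou} prove Theorem \ref{T:Liou}, and depend only on Section \ref{S:back}. Theorem \ref{T:main} is proved in Section \ref{S:res}.

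\section{Background on the ZK equation}\label{S:back}

\begin{theorem}[Herr-Kinoshita \cite{HK}, see also \cite{MP}]\label{T:wp}
For every $u_0\in H^1(\R^3)$, the problem \eqref{ZK} has a solution $u\in C(\R;H^1)$, unique in a Bourgain-type class, which conserves $M$ and $E$. It depends continuously on $u_0$ in $C([-T,T];H^1)$ for every $T$. If $u_0\in H^k$, $k\ge1$, then $u\in C(\R;H^k)$.
\end{theorem}

By a \emph{solution} we mean one given by this theorem. It is bounded in $H^1$ by the Gagliardo-Nirenberg inequality, and it is symmetric if $u_0$ is. By a \emph{weak solution} we mean any distributional solution in $L^\infty(\R;H^1)$. A weak solution has $u_t\in L^\infty H^{-2}$, so it is uniformly continuous with values in $L^2$. Throughout, $A$ denotes a bound for $\|u(t)\|_{H^1}$, and constants may depend on $A$.

We use the following functions of $(t,x_1)$, where $\nabla'=\nabla_{x'}$:
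\begin{gather*}
\sm=\int u^2\,dx',\qquad \sj=-\int\Big(3u_{x_1}^2+|\nabla'u|^2-\frac43u^3\Big)dx',\qquad \se=\int\big(3|\nabla u|^2-2u^3\big)dx',\\
\sk=-\int\Big(9|\nabla u_{x_1}|^2+3|\nabla\nabla'u|^2+6u^2(\Delta u+u_{x_1x_1})+3u^4\Big)dx',\\
\sh=\int\big(u^2+|\nabla u|^2+|\nabla^2u|^2\big)dx'.
\end{gather*}
Note that $\int\se\,dx_1=6E$.

\begin{lemma}[Local conservation laws]\label{L:laws}
Let $\phi(t,x)$ and $\psi(t,x_1)$ be smooth and bounded together with their derivatives.

(a) Every weak solution satisfies
\begin{equation}\label{mass}
\begin{aligned}
\frac d{dt}\int\phi u^2={}&\int(\phi_t+\partial_{x_1}\Delta\phi)u^2-\int\phi_{x_1}\Big(3u_{x_1}^2+|\nabla'u|^2-\frac43u^3\Big)\\
&-2\int u_{x_1}\nabla'\phi\cdot\nabla'u .
\end{aligned}
\end{equation}

(b) Every weak solution in $L^2_{loc}(\R;H^2(\R^3))$ satisfies
\begin{equation}\label{energy}
\frac d{dt}\int\psi\,\se\,dx_1=\int(\psi_t\,\se+\psi_{x_1}\sk)\,dx_1+\int\partial_{x_1}^3\psi\,(3|\nabla u|^2+2u^3)\,dx.
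\end{equation}

(c) Every solution satisfies
\begin{equation}\label{kato}
\int_{t_0}^{t_0+T}\!\!\int_a^{a+T}\sh\,dx_1dt\le C(A)\,T\qquad(t_0,a\in\R,\ T\ge1).
\end{equation}
It also satisfies the integrated form of \eqref{energy}, with $\le$ in place of $=$, if $\psi_{x_1}\ge0$ and $\psi_{x_1}$ has bounded support over the time interval considered.
\end{lemma}

\begin{proof}
For smooth solutions, \eqref{mass} follows by integration by parts. With $H=\Delta u+u^2$ and $\psi=\psi(x_1)$, we have
$$
\frac d{dt}\int\psi\,\se=6\int H_{x_1}(\psi H+\psi'u_{x_1})=-3\int\psi'H^2-6\int H(\psi'u_{x_1})_{x_1},
$$
which gives \eqref{energy}. For a weak solution, mollify in $x$. The mollification $u^\eta$ solves the equation with the error $\partial_{x_1}((u^\eta)^2-(u^2)^\eta)$. This error tends to zero in $L^2_{loc}H^{-1}$ in case (a), and in $L^2_{loc}L^2$ in case (b), which proves both statements.

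For (c), observe that $-\sk\ge\int(|\nabla^2u|^2-Cu^4)\,dx'$. For smooth solutions, \eqref{kato} follows from \eqref{energy} with $\psi=\psi_0((x_1-a)/T)$, where $\psi_0'\ge0$ and $\psi_0'=1$ on $[0,1]$. We then approximate the data by Theorem \ref{T:wp}. The terms quadratic in $\nabla^2u$ have a sign and are weakly lower semicontinuous, and all other terms converge.
\end{proof}

\begin{lemma}\label{L:far}
Let $K\ge1$. A weak solution satisfies the first of the following bounds, and a solution satisfies both:
$$
\limsup_{T\to\infty}\sup_{|t|\le T}\int_{|x|>KT}u(t)^2\le\frac CK,\qquad \limsup_{T\to\infty}\|u(T)\|^2_{H^1(x_1>KT)}\le\frac C{\sqrt K}.
$$
\end{lemma}

\begin{proof}
Let $\psi_0$ be nondecreasing, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. For the first bound, use \eqref{mass} with $\phi=\psi_0(|x|/KT)$. For the second, use Lemma \ref{L:laws}(c) with $\psi=\psi_0(x_1/KT)$, together with $\sk\le C\int u^4dx'$ and $\int\psi|u|^3\le C\|\psi u\|_{L^2}$.
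\end{proof}

\section{Virial-type estimates}\label{S:virial}

The flux of $6E+zM$ through a plane moving with speed $z$ is $-\sd_z$, where
$$
\sd_z=(z\se-\sk)+z(z\sm-\sj).
$$
For $z>0$ in a bounded set,
\begin{equation}\label{dlow}
\sd_z\ge-C\int(|u|^3+u^4)\,dx'.
\end{equation}
We show that $\sd_z$ is nonnegative on average.

Let $u_n$ be symmetric solutions with a common bound $A$, and let $T_n\to\infty$. Put $\so=\int_{|x'|>\sqrt{T_n}}u_n^2\,dx'$. By \eqref{kato}, along a subsequence the limits
$$
\bar\sa(\chi)=\lim_{n\to\infty}\frac1{T_n}\iint\chi\Big(\frac t{T_n},\frac{x_1}{T_n}\Big)\sa[u_n]\,dx_1dt,\qquad \sa\in\{\sm,\sj,\se,\sk,\so\},
$$
exist for all $\chi\in C_c(\R^2)$. They are Radon measures in the variables $(s,y)=(t,x_1)/T_n$.

\begin{proposition}\label{P:avg}
We have $\bar\se+\bar\sj\ge0$. Let $z$ be a positive continuous function on an open set $\mathcal O\subset\R^2$. Then
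$$
\bar\sd_z:=(z\bar\se-\bar\sk)+z(z\bar\sm-\bar\sj)\ge0\quad\text{on }\mathcal O.
$$
If $\bar\sd_z=0$ on $\mathcal O$, then $\bar\sj=z\bar\sm=-\bar\se$ and $\bar\so=0$ on $\mathcal O$.
\end{proposition}

\begin{proof}
Fix $\chi\in C_c(\R^2)$, $\chi\ge0$.

\smallskip
\noindent\textbf{1. A measure on the limit solutions.}
Let $\cK$ be the set of symmetric weak solutions with bound $A$ which satisfy \eqref{kato}. It is compact and metrizable in the topology of $C_{loc}(\R;L^2_{loc})$. On $\cK\setminus\{0\}$ consider the measures $\nu_n$ given by
$$
\int F\,d\nu_n=\frac1{T_n}\iint\chi\Big(\frac t{T_n},\frac a{T_n}\Big)F\big(u_n(t+\cdot,a\ve_1+\cdot)\big)\,da\,dt,\qquad F(0)=0 .
$$
By conservation of mass, $U(0)\ne0$ if $U\ne0$. Hence each $F\in C_c(\cK\setminus\{0\})$ satisfies $|F(U)|\le C\int_{|x|<R}U(0)^2$ for some $C,R$. So the integral of $|F|$ over $a$ is bounded uniformly in $t$ and $n$. It follows that a subsequence of $\nu_n$ converges vaguely to a Radon measure $\nu$. Since $\chi$ is uniformly continuous, it also follows that $\nu$ is invariant under translations in $t$ and $x_1$.

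For a density $\sa$, put $\sa^\square(U)=\int_0^1\!\int_0^1\sa[U]\,dx_1dt$. By \eqref{kato}, $\int\sh^\square d\nu_n$ is bounded, and $\int\sa^\square d\nu_n\to\bar\sa(\chi)$ for $\sa=\sm,\sj,\se,\sk$.

We claim that the cubic and quartic terms pass to the limit. By symmetry, a unit ball at distance $R$ from the axis carries mass $O(1/R)$. Thus $\|U(t)\|_{L^q(|x'|>R)}\to0$ as $R\to\infty$ for $q=3,4$, uniformly on $\cK$. Consequently, convergence in $\cK$ implies convergence in $C([0,1];L^3\cap L^4(S))$, where $S=\{0<x_1<1\}$. It also implies weak convergence in $L^2([0,1];H^2(S))$. So each cubic or quartic term $F$ of $\sa^\square$ is continuous on $\cK$. By the Sobolev inequality,
$$
|F(U)|\le C\sup_{0\le t\le1}\|U(t)\|_{L^3\cap L^4(S)}\ \sh^\square(U),
$$
and the supremum tends to zero as $U\to0$. Therefore $\int F\,d\nu_n\to\int F\,d\nu$.

The quadratic terms are lower semicontinuous. Hence $\int\sh^\square d\nu<\infty$, and there are numbers $\delta_0,\dots,\delta_3\ge0$ with
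\begin{equation}\label{defects}
\begin{aligned}
\bar\sm(\chi)&=\int\sm^\square d\nu+\delta_0,&\qquad\bar\sj(\chi)&=\int\sj^\square d\nu-3\delta_1-\delta_2,\\
\bar\se(\chi)&=\int\se^\square d\nu+3\delta_1+3\delta_2,&\bar\sk(\chi)&=\int\sk^\square d\nu-\delta_3 .
\end{aligned}
\end{equation}
Applying lower semicontinuity to the mass in $|x'|<R$ and letting $R\to\infty$, we also get $\bar\so(\chi)\le\delta_0$.

\smallskip
\noindent\textbf{2. Averages of time derivatives.}
We factor out the translations $\tau_a$ in $x_1$, as in the construction of Palm measures \cite{Me}. Let
$$
w(U)=\frac1{M[U]}\int_0^1\sm(0,x_1)\,dx_1,\qquad \la F\ra=\int Fw\,d\nu .
$$
Since $\int w(\tau_aU)\,da=1$, Fubini's theorem and the invariance of $\nu$ give
\begin{equation}\label{palm}
\int F\,d\nu=\Big\la\int_\R F\circ\tau_a\,da\Big\ra,\qquad\text{in particular}\quad\int\sa^\square d\nu=\Big\la\int_0^1\!\!\int_\R\sa\,dx_1dt\Big\ra .
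\end{equation}
Let $\vartheta$ be a time translation and let $B\ge0$ be invariant under all $\tau_a$. Taking $F=(Bw)\circ\vartheta$ in \eqref{palm}, we get $\la B\circ\vartheta\ra=\la B\ra$. Since $\int\sh^\square d\nu<\infty$, it follows that almost every $U$ lies in $L^2_{loc}(\R;H^2(\R^3))$. By Lemma \ref{L:laws}(b), such a $U$ conserves $E$.

Call $g$ \emph{admissible} if it is a bounded Borel function of $(M[U],E[U])$ which vanishes for small $M[U]$. Since $\la M\ra<\infty$, such a $g$ is integrable. Let $B$ be a continuous functional on $H^1$, bounded on bounded sets and invariant under translations in $x_1$. Then
\begin{equation}\label{zero}
\big\la g\,\big(B(U(1))-B(U(0))\big)\big\ra=0 .
\end{equation}
We write
$$
J=\int_0^1\!\!\int_\R\sj\,dx_1dt,\qquad K=\int_0^1\!\!\int_\R\sk\,dx_1dt,\qquad c=c(U)=-\frac{6E[U]}{M[U]}.
$$
All the limits in the next two steps are dominated by a multiple of $\int_0^1\|U\|_{H^2}^2dt$, which is integrable.

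\smallskip
\noindent\textbf{3. The virial identity.}
Let $\mathcal P=\partial_{x_1}(\partial_{x_1}^2-\ep^2)^{-1}$. This is a primitive in $x_1$, truncated at distance $1/\ep$. Let $b(x')=x'\varphi(|x'|/R)$, where $\varphi\in C_c^\infty(\R)$ equals $1$ near $0$, and let $\Lambda=b\cdot\nabla'+\frac12\operatorname{div}b$. The operators $\mathcal P$ and $\Lambda$ are skew-symmetric and commute. The virial functional is
$$
B(U)=(\mathcal PU,\Lambda U)_{L^2},\qquad\text{and}\qquad\frac d{dt}B(U)=-2\big(\partial_{x_1}\mathcal P(\Delta U+U^2),\Lambda U\big).
$$
Insert this in \eqref{zero} and let $\ep\to0$. The operator $\partial_{x_1}\mathcal P$ has norm at most $1$ and tends strongly to the identity. Moreover, summing over $j,k\in\{2,3\}$,
$$
(\Delta U+U^2,\Lambda U)=-\int\partial_jb_k\,\partial_jU\partial_kU+\frac14\int(\Delta\operatorname{div}b)U^2+\frac16\int(\operatorname{div}b)U^3 .
$$
As $R\to\infty$, this tends to $-\int|\nabla'U|^2+\frac13\int U^3=-\frac12\int(\sj+\se)\,dx_1$. Hence
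\begin{equation}\label{vir}
\la gJ\ra=\la g\,cM\ra\qquad\text{for all admissible }g.
\end{equation}

\smallskip
\noindent\textbf{4. The centers of mass and energy.}
Now let $b(r)=r\varphi(r/R)$ for $r\in\R$, and
$$
B(U)=\iint b(x_1-y_1)\,\sm(x_1)\,\se(y_1)\,dx_1dy_1 .
$$
By \eqref{mass} and \eqref{energy},
$$
\frac d{dt}B(U)=\iint b'(x_1-y_1)\big[\sj(x_1)\se(y_1)-\sm(x_1)\sk(y_1)\big]dx_1dy_1+O(R^{-2}M).
$$
Using \eqref{zero} and letting $R\to\infty$, we get $\la g\,(6EJ-MK)\ra=0$. Take $g=M^{-1}\mathbf 1_{M>\delta}$, use \eqref{vir} with $c\mathbf 1_{M>\delta}$ and with $\mathbf 1_{M>\delta}$, and let $\delta\to0$. This gives
$$
\la J\ra=\la cM\ra,\qquad\la K\ra=-\la c^2M\ra .
$$

\smallskip
\noindent\textbf{5. Conclusion.}
By \eqref{defects} and \eqref{palm}, $(\bar\se+\bar\sj)(\chi)=2\delta_2\ge0$. For a constant $z>0$,
$$
\bar\sd_z(\chi)=\big\la(c-z)^2M\big\ra+z^2\delta_0+6z\delta_1+4z\delta_2+\delta_3\ge0 .
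$$
Since $\chi\ge0$ is arbitrary and $2|c-z|\le\eta+\eta^{-1}(c-z)^2$, we obtain the inequalities of measures
$$
\bar\sd_z\ge0,\qquad|\bar\sj-z\bar\sm|+|\bar\se+z\bar\sm|+\bar\so\le\eta\,\bar\sm+C(\eta,z)\,\bar\sd_z
$$
for all constants $z,\eta>0$, with $C$ continuous. Consider the densities with respect to a common dominating measure. Outside one null set they satisfy these inequalities for all rational $z,\eta$, hence for all $z,\eta$. We may thus let $z$ depend on $(s,y)$, and the proposition follows.
\end{proof}

\section{Monotonicity}\label{S:mono}

For a symmetric solution and $t,\beta>0$, define
$$
\cM(t,\beta)=\int_{\beta t}^\infty\sm\,dx_1,\qquad\cE(t,\beta)=\int_{\beta t}^\infty\se\,dx_1,\qquad\cG=\cE+\beta\cM .
$$
Fix an interval $I=(\beta_0,\beta_1)$ with $0<\beta_0<\beta_1<\infty$. In this section $z=x_1/t$, and $\alpha(\beta)$ is either a constant in $I$ or the function $\beta$. By Lemma \ref{L:laws}, for $0\le\chi\in C_c^\infty(I)$ and $t\ge1$,
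\begin{align}
\frac d{dt}\int\chi\cM\,d\beta&=\frac1t\int\chi(z)(\sj-z\sm)\,dx_1+O(t^{-3}),\label{dM}\\
\frac d{dt}\int\chi(\cE+\alpha\cM)\,d\beta&\le-\frac1t\int\chi(z)\big[(z\se-\sk)+\alpha(z)(z\sm-\sj)\big]dx_1+Ct^{-3},\label{dG}
\end{align}
the latter in integrated form. For $\alpha(\beta)=\beta$, the bracket is $\sd_z$.

Where the mass is small, the bracket is positive at each time. This is the usual monotonicity mechanism of \cite{MM1,CMPS,FHR}.

\begin{lemma}\label{L:small}
There exist $m_0,\kappa>0$, depending on $I$ and $A$, such that if $\chi\in C_c^\infty(I)$ and $\int_{z\in\supp\chi}\sm\,dx_1\le m_0$, then
$$
\int\chi^2(z)\big[(z\se-\sk)+\alpha(z)(z\sm-\sj)\big]dx_1\ge\kappa\int\chi^2(z)\,\sm\,dx_1-C_\chi t^{-2}.
$$
\end{lemma}

\begin{proof}
The bracket is at least $2\kappa\int(u^2+|\nabla u|^2)dx'-C\int(|u|^3+u^4)dx'$ for some $\kappa>0$. With $S=\{z\in\supp\chi\}$,
$$
\int\chi^2(|u|^3+u^4)\le\|u\|_{L^2(S)}\|\chi u\|_{L^4}^2+\|u\|_{L^3(S)}^2\|\chi u\|_{L^6}^2\le Cm_0^{1/2}\|\chi u\|_{H^1}^2 .
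$$
Since $\|\chi u\|_{H^1}^2\le2\int\chi^2(u^2+|\nabla u|^2)+C_\chi t^{-2}$, it suffices to take $m_0$ small.
\end{proof}

Let again $u_n$ be symmetric solutions with a common bound $A$. The functions $\cM_n(t,\cdot)$ and $\cG_n(t,\cdot)$ are uniformly bounded and have uniformly bounded variation on $I$. So they form a precompact set in $L^1(I)$. If $T_n\to\infty$ and $(\cM_n,\cG_n)(T_n,\cdot)\to(\mu,G)$ in $L^1(I)^2$, we call $(\mu,G)$ the \emph{state at $T_n$}. The function $\mu$ is nonincreasing. We pass to subsequences freely, so that all the states considered exist. Inequalities between states hold almost everywhere on $I$.

\begin{lemma}[Comparable times]\label{L:one}
Let $(\mu,G)$ and $(\tilde\mu,\tilde G)$ be the states at $T_n\le\tilde T_n$.

(a) If $\tilde T_n/T_n$ is bounded, then $\tilde G\le G$.

(b) If $\tilde T_n=2T_n$ and $\tilde G=G$, then $\tilde\mu=\mu=G'$, and $\mu$ is a step function with finitely many jumps.
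\end{lemma}

\begin{proof}
Let $\tilde T_n/T_n\to L$. Integrate \eqref{dG} with $\alpha(\beta)=\beta$ over $[T_n,\tilde T_n]$. By \eqref{dlow}, we can insert a continuous cutoff in $s=t/T_n$, supported in $(1,L)$, at an arbitrarily small cost. Hence
$$
\int\chi\,(\tilde G-G)\,d\beta\le-\int_{1<s<L}s^{-1}\chi(y/s)\,d\bar\sd_{y/s},
$$
and (a) follows from Proposition \ref{P:avg}.

In case (b), $\bar\sd_{y/s}$ vanishes on $\{1<s<2,\ y/s\in I\}$. So $\bar\sj=(y/s)\bar\sm=-\bar\se$ there. By \eqref{dM}, $\cM_n(sT_n,\cdot)\to\mu$ uniformly for $s\in[1,2]$. By (a), $\cG_n(sT_n,\cdot)\to G$ for each such $s$. Now
$$
\int(\chi'\cG+\chi\cM)\,d\beta=\int\chi(z)(\se+z\sm)\,dx_1 .
$$
Averaging in $s$ and passing to the limit gives $G'=\mu$.

If the variation of $\mu$ on an open subinterval is less than $m_0$, then Lemma \ref{L:small} applies for large $n$ to every $\chi$ supported there. Since $\bar\sd_{y/s}=0$, it shows that $\mu$ is constant on this subinterval. So $\mu$ is locally constant away from its jumps of size at least $m_0$.
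\end{proof}

The errors in Lemma \ref{L:one}(a) need not be summable over dyadic times. The next result shows that they nevertheless do not accumulate.

\begin{proposition}[Almost monotonicity]\label{P:mono}
If $(\mu,G)$ and $(\tilde\mu,\tilde G)$ are the states at arbitrary times $T_n\le\tilde T_n$, $T_n\to\infty$, then $\tilde G\le G$.
\end{proposition}

\begin{proof}
Consider all subsequential limits $H$ of $\cG_n(S_n,\cdot)$, with $S_n\in[T_n,\tilde T_n]$, such that $H\le G$. They form a nonempty compact subset of $L^1(I)$. Fix one which minimizes $\int_IH$, together with the corresponding subsequence and times $S_n$. If $\tilde T_n/S_n$ has a bounded subsequence, then $\tilde G\le H\le G$ by Lemma \ref{L:one}(a). So assume that $\tilde T_n/S_n\to\infty$.

By Lemma \ref{L:one}(a) and minimality, $\cG_n(2S_n,\cdot)\to H$. By Lemma \ref{L:one}(b), the state at $S_n$ is $(H',H)$, and $H'$ is a step function. Let $I_1,\dots,I_k$ be the maximal open intervals on which $H$ is affine. Choose $\chi_i\in C_c^\infty(I_i)$ with $\int\chi_i^2=1$. Since $\cM_n(t,\cdot)$ is monotone, there is $\delta>0$ such that the condition
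\begin{equation}\label{tube}
\|\cM_n(t,\cdot)-H'\|_{L^1(I)}\le\delta
\end{equation}
implies the hypothesis of Lemma \ref{L:small} for each $\chi_i$. Let $S_n^*$ be the largest time in $[S_n,\tilde T_n]$ such that \eqref{tube} holds on $[S_n,S_n^*]$. By \eqref{dG} and Lemma \ref{L:small}, for every constant $\alpha\in I_i$,
\begin{equation}\label{exact}
\limsup_{n\to\infty}\sup_{S_n\le t\le S_n^*}\int\chi_i^2(\cE_n+\alpha\cM_n)(t,\beta)\,d\beta\le\int\chi_i^2\big(H+(\alpha-\beta)H'\big)d\beta=H(\alpha).
\end{equation}

We claim that the state at $S_n^*$ is $(H',H)$. Granting this, \eqref{tube} is strict at $t=S_n^*$ for large $n$. Hence $S_n^*=\tilde T_n$ and $\tilde G=H\le G$.

If $S_n^*/S_n$ is bounded, then $\cG_n$ tends to $H$ at both $S_n^*$ and $2S_n^*$, by Lemma \ref{L:one}(a) and minimality. The claim follows from Lemma \ref{L:one}(b).

Suppose that $S_n^*/S_n\to\infty$. By a diagonal argument, $\cG_n(2^{-l}S_n^*,\cdot)\to H_l$ for every integer $l\ge0$. By Lemma \ref{L:one}(a), $H_0\le H_1\le\cdots$, and these functions converge in $L^1(I)$ to some $H_\infty$. Choose $l_n\to\infty$ so slowly that $R_n=2^{-l_n}S_n^*\ge S_n$ and that $\cG_n$ tends to $H_\infty$ at both $R_n$ and $2R_n$. By Lemma \ref{L:one}(b), the state at $R_n$ is $(H_\infty',H_\infty)$. In particular, $H_\infty$ is concave. For $\alpha\in I_i$, concavity and \eqref{exact} at $t=R_n$ give
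$$
H_\infty(\alpha)\le\int\chi_i^2\big(H_\infty+(\alpha-\beta)H_\infty'\big)d\beta\le H(\alpha).
$$
Thus $H_0\le H_1\le H$, and minimality forces $H_0=H_1=H$. The claim follows from Lemma \ref{L:one}(b), applied at the times $S_n^*/2$ and $S_n^*$.
\end{proof}

\begin{corollary}\label{C:macro}
Let $u$ be a symmetric solution. As $t\to+\infty$, $(\cM,\cG)(t,\cdot)$ converges in $L^1_{loc}(0,\infty)$ to a pair $(\cG_\infty',\cG_\infty)$, with $\cG_\infty$ Lipschitz. There exist a set $\mathcal C\subset(0,\infty)$ with no accumulation point in $(0,\infty)$, and numbers $m_c>0$, such that for all $\chi\in C_c^\infty(0,\infty)$,
\begin{equation}\label{macro}
\int\chi\Big(\frac{x_1}t\Big)\sm\,dx_1\to\sum_{c\in\mathcal C}m_c\chi(c),\qquad\int\chi\Big(\frac{x_1}t\Big)\se\,dx_1\to-\sum_{c\in\mathcal C}c\,m_c\chi(c).
\end{equation}
\end{corollary}

\begin{proof}
Take $u_n=u$. Any two sequences of times tending to infinity have subsequences ordered in either way. So by Proposition \ref{P:mono}, $\cG(t,\cdot)$ has only one limit point $\cG_\infty$. By Lemma \ref{L:one}(b), $\cM(t,\cdot)\to\cG_\infty'$ and $-\cG_\infty''=\sum m_c\delta_c$. Finally, $\cE(t,\cdot)\to\cG_\infty-\beta\cG_\infty'$, whose derivative is $\sum c\,m_c\delta_c$.
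\end{proof}

\section{Decay estimates}\label{S:decay}

In this section and the next, $U$ satisfies the assumptions of Theorem \ref{T:Liou}. By scaling, $c=1$. The function $V(t,y)=U(t,y+t\ve_1)$ solves
$$
V_t=\partial_{y_1}(V-\Delta V-V^2).
$$
We use the Fourier transform $\hat f(\zeta)=\int e^{-i\zeta\cdot y}f\,dy$ at complex points $\zeta=\xi+iv$, where it is the transform of $e^{v\cdot y}f$ at $\xi$. With $N=\widehat{V^2}$, wherever the transforms converge,
\begin{equation}\label{ode}
\partial_t\hat V=ih(\zeta)\hat V-i\zeta_1N,\qquad h(\zeta)=\zeta_1(1+\zeta\cdot\zeta),
\end{equation}
and
\begin{equation}\label{imh}
\im h=v_1(1-|v|^2)+v_1(3\xi_1^2+|\xi'|^2)+2\xi_1\,v'\cdot\xi'.
\end{equation}
Let $\cS=\{\zeta\in\C^3:\im h=0\}$. A function of $t$ is \emph{subexponential} if it is $O(e^{\ep|t|})$ for every $\ep>0$. If $\zeta\notin\cS$ and $N(\cdot,\zeta)$ is subexponential, then the only subexponential solution of \eqref{ode} is
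\begin{equation}\label{duh}
\hat V(t,\zeta)=-i\zeta_1\int_{\mp\infty}^te^{i(t-s)h(\zeta)}N(s,\zeta)\,ds\qquad\text{for }\pm\im h(\zeta)>0 .
\end{equation}
The \emph{tube} over a set $D\subset\R^3$ is $\R^3+iD$.

\subsection{Exponential decay}
Let $\Gamma_\pm=\{|v|<1,\ |v'|<\pm\sqrt3\,v_1\}$. By \eqref{imh}, $\pm\im h\gtrsim1+|\xi|^2$ for $v$ in a compact subset of $\Gamma_\pm$. Let $\cD_0$ be the convex hull of $\Gamma_+\cup\Gamma_-$. Every direction is within an angle $\pi/6$ of one of these two sectors, so $\cD_0$ contains the ball $|v|<\sqrt3/2$.

\begin{lemma}\label{L:exp}
For $v$ in a compact subset of $\cD_0$, every Schwartz seminorm of $e^{v\cdot y}V(t)$ is subexponential, uniformly in $v$. Moreover, there is an absolute constant $\delta_*>0$ such that if
\begin{equation}\label{rho}
\|V(t)\|_{L^2(|y|>\rho(t))}\le\delta_*\qquad\text{for all }t
\end{equation}
holds with $\rho(t)=C\log(2+|t|)$, then each of these seminorms grows at most polynomially.
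\end{lemma}

\begin{proof}
By \eqref{nonrad} and continuity in $L^2$, for every $\ep>0$ the bound \eqref{rho} holds with $\rho(t)=R_\ep+\ep|t|$. In this proof, \emph{slow} means subexponential for the first statement, and polynomially bounded for the second.

\smallskip
\noindent\textbf{1. Small weights.} We adapt the argument of \cite{MM1,LM}. Let $|v'|\le v_1$ and $0<|v|\le\frac14$. Let $\psi(r)=(1+e^{-r})^{-1}$, so that $|\psi''|,|\psi'''|\le\psi'\le e^r$. For $t\le t_0$, evaluate $\psi$ at $v\cdot y-b-\frac12v_1(t_0-t)$, where $b>0$. By \eqref{mass},
$$
\frac d{dt}\int\psi V^2\le-\frac{v_1}4\int\psi'(V^2+|\nabla V|^2)+\frac43v_1\int\psi'|V|^3 .
$$
The part of the last integral over $|y|>\rho(t)$ is at most $\delta_*\|\sqrt{\psi'}\,V\|_{L^4}^2$, and it is absorbed if $\delta_*$ is small. The other part is at most $Ce^{\rho(t)-b-v_1(t_0-t)/2}$. By \eqref{nonrad}, $\int\psi V^2\to0$ as $t\to-\infty$. Integrate in $t$, multiply by $e^b$ and let $b\to\infty$. We get
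$$
\int e^{v\cdot y}V(t_0)^2\le C\int_{-\infty}^{t_0}e^{\rho(t)-v_1(t_0-t)/2}\,dt,
$$
which is slow. The reflection $V(-t,-y)$ gives the same for $-v$. Let $\cD$ be the interior of the set of $v$ for which $\|e^{v\cdot y}V(t)\|_{L^2}$ is slow. It is convex by H\"older's inequality, and so it contains $0$.

\smallskip
\noindent\textbf{2. Smoothness.} Suppose that $\|V(t)\|_{H^k}$ is slow for some real $k\ge1$. By interpolation, $\|e^{v\cdot y/2}V\|_{H^{k-1/10}}$ is slow for small $v$. By the product estimate in Sobolev spaces, so is $\|e^{v\cdot y}V^2\|_{H^{k-3/4}}$. Take $v=\pm a\ve_1$ with $a>0$ small. In \eqref{duh} we then have, for some $\kappa>0$,
$$
|\zeta_1|\,(1+|\xi|)^{9/10}\,|e^{i(t-s)h}|\le C|t-s|^{-19/20}e^{-\kappa|t-s|}.
$$
So $\|e^{\pm ay_1}V\|_{H^{k+3/20}}$ is slow. Adding the two functions and dividing by $\cosh ay_1$, we see that $\|V\|_{H^{k+3/20}}$ is slow. Hence all Sobolev norms of $V$ are slow. By interpolation, all Schwartz seminorms of $e^{v\cdot y}V$ are slow, uniformly on compact subsets of $\cD$.

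\smallskip
\noindent\textbf{3. Larger weights.} On the tube over $2\cD$, the function $N$ is holomorphic and rapidly decreasing in $\xi$, with slow bounds. The right side of \eqref{duh} has the same properties on the tube over the convex set $\Gamma_\pm\cap2\cD$, and it equals $\hat V$ over $\Gamma_\pm\cap\cD$. Shifting the contour in the inversion formula, we get $\Gamma_\pm\cap2\cD\subset\cD$. By iteration, $\Gamma_\pm\subset\cD$, and thus $\cD_0\subset\cD$.
\end{proof}

In particular, $N$ is holomorphic and locally uniformly subexponential on $\Omega_0=\{|\im\zeta|<\sqrt3\}$. We use \eqref{duh} to extend $\hat V(t,\cdot)$ holomorphically to $\Omega_0\setminus\cS$.

\subsection{Continuation across $\cS$}
Let $\Omega\subset\C^3$ be open and let $g$ be holomorphic on $\Omega\setminus\cS$. We call a point of $\Omega$ \emph{regular} for $g$ if $g$ extends holomorphically to a neighborhood of it. Real points are regular for $\hat V(0,\cdot)$, since $0\in\cD_0$. The next lemma is a form of Hartogs' theorem, compare \cite{HT}.

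\begin{lemma}\label{L:path}
Let $\omega\in\R$, and consider a continuous path in $\Omega\cap\{h=\omega\}$ on which $\nabla h\ne0$. If one point of the path is regular for $g$, then all its points are.
\end{lemma}

\begin{proof}
The regular points form an open set, so it suffices to show that a limit of regular points of the path is regular. Near the limit point use holomorphic coordinates $(h,z)\in\C\times\C^2$. Choose a regular point $(\omega,z^0)$ of the path and a polydisc $P$ with center $z^0$ and radius $r$, such that $\{\omega\}\times P$ contains the limit point and is relatively compact in the chart. Expand $g=\sum_\gamma g_\gamma(h)(z-z^0)^\gamma$ for $h$ in a small disc about $\omega$.

The functions $|\gamma|^{-1}\log|g_\gamma|$ are subharmonic and uniformly bounded above. For nonreal $h$ their upper limit is at most $-\log r$, since $g(h,\cdot)$ is holomorphic on $P$. By the sub-mean value inequality and Fatou's lemma, the same holds for real $h$. By Hartogs' lemma \cite[Theorem 1.6.13]{Ho}, such a pointwise bound on the upper limit is locally uniform. So the series converges locally uniformly on the product of the disc and $P$.
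\end{proof}

The critical points of $h$ are the points with $\zeta_1=0=1+\zeta\cdot\zeta$, and the two points $(\pm i/\sqrt3,0,0)$, where $h$ is not real. So the condition $\nabla h\ne0$ in the lemma holds whenever $\zeta_1\ne0$.

We next use the positivity of $V^2$. Put $g_0(\zeta)=(1+\zeta\cdot\zeta)\hat V(0,\zeta)$ and $\lambda(v)=v_1(|v|^2-1)$.

\begin{lemma}\label{L:abel}
Let $|v^0|<\sqrt3$, $\lambda(v^0)=0$ and $\nabla\lambda(v^0)\ne0$. If $iv^0$ is regular for $g_0$, then
$$
\int_{-T}^T\!\int e^{v^0\cdot y}V^2\,dy\,dt\le CT\qquad\text{for }T\ge1.
$$
\end{lemma}

\begin{proof}
For $\lambda=\lambda(v)\ne0$, formula \eqref{duh} reads
$$
g_0(iv)=|\lambda|\int_0^\infty e^{-|\lambda|s}\int e^{v\cdot y}V(s\operatorname{sgn}\lambda,y)^2\,dy\,ds .
$$
Take $v=v^0\pm T^{-1}\nabla\lambda(v^0)$ with $T$ large. Then $\pm\lambda$ is comparable to $1/T$, and the left side is bounded. For $|y|\le T$ we have $e^{v^0\cdot y}\le Ce^{v\cdot y}$, so this region contributes at most $CT$. For $|t|\le T$ and small $a>0$, Lemma \ref{L:exp} gives
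$$
\int_{|y|>T}e^{v^0\cdot y}V(t)^2\le e^{-aT}\int e^{v^0\cdot y+a|y|}V(t)^2\le C,
$$
which completes the proof.
\end{proof}

\begin{proposition}\label{P:pole}
Every point $iv$ with $|v|=1$ and $|v_1|=\frac12$ is regular for $g_0$. The seminorms in Lemma \ref{L:exp} grow at most polynomially.
\end{proposition}

\begin{proof}
After a rotation in $y'$, we may assume that $v=(\pm\frac12,\frac{\sqrt3}2,0)$.

\smallskip
\noindent\textbf{1.} The path $(0,\frac32e^{i\theta},0)$, $0\le\theta\le\frac\pi2$, lies in $\Omega_0\cap\{h=0\}$ and starts at a real point. On it, $1+\zeta\cdot\zeta\ne0$. Lemmas \ref{L:path} and \ref{L:abel} give
\begin{equation}\label{trans}
\int_{-T}^T\!\int e^{3y_2/2}V^2\,dy\,dt\le CT\qquad(T\ge1).
\end{equation}

\smallskip
\noindent\textbf{2.} Let $\omega$ be real with $0<|\omega|<\frac14$. The points
\begin{equation}\label{curve}
\zeta=\Big(\zeta_1,\ i\sqrt{1+\zeta_1^2-\omega/\zeta_1},\ 0\Big)
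\end{equation}
satisfy $h=\omega$. Move $\zeta_1$ from $1$ to $\frac12$ along the real axis, then to $\frac12\operatorname{sgn}\omega$ along the circle $|\zeta_1|=\frac12$. So far the radicand has positive real part. Then move $\zeta_1$ along the real axis towards $0$ until the radicand vanishes. On this path $|\im\zeta|^2\le\frac52$ and $\zeta_1\ne0$, and its last point is real. So its first point is regular for $g_0$.

Near $\zeta^0=(1,i\sqrt2,0)$, the functions $(h,\zeta_1,\zeta_3)$ are coordinates. By Lemma \ref{L:path} again, all points with $h\ne0$ in a small coordinate polydisc about $\zeta^0$ are regular.

\smallskip
\noindent\textbf{3.} In this polydisc fix real values of $\zeta_1$ and $\zeta_3$. Then $\im\zeta=(0,v_2,0)$ with $0<v_2<\frac32$. By \eqref{duh} and \eqref{trans}, $|g_0|\le C/|\im h|$. The sub-mean value inequality for $\log|g_0|$ on the disc of center $h$ and radius $|h|/2$ improves this to $|g_0|\le C/|h|$. The same two bounds hold for $\hat V(0,\cdot)$ itself, for the same reasons. Hence the Laurent coefficients of $\hat V(0,\cdot)$ in $h$ of order at most $-2$ vanish for real $(\zeta_1,\zeta_3)$. Being holomorphic in $(\zeta_1,\zeta_3)$, they vanish identically. So $\zeta^0$ is regular for $g_0=h\hat V(0,\cdot)/\zeta_1$.

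Now use \eqref{curve} with $\omega=0$. Move $\zeta_1$ from $1$ to $\frac12$, and then along a quarter circle to $\pm\frac i2$. Lemma \ref{L:path} shows that $iv$ is regular.

\smallskip
\noindent\textbf{4.} Apply Lemma \ref{L:abel} to the eight vectors $(\pm\frac12,\pm\frac{\sqrt3}2,0)$ and $(\pm\frac12,0,\pm\frac{\sqrt3}2)$. We get $\int_{-T}^T\int e^{|y|/2}V^2\le CT$. Since $V$ is uniformly continuous in $L^2$, for each $t$ there is therefore $t'$ with
$$
\|V(t)-V(t')\|_{L^2}\le\delta_*/2,\qquad\int e^{|y|/2}V(t')^2\le C(1+|t|).
$$
So \eqref{rho} holds with $\rho(t)=C\log(2+|t|)$.
\end{proof}

\section{Decay of the time derivative and the Liouville theorem}\label{S:Liou}

Let $W=V_t$. Then $\hat W$ satisfies \eqref{ode} and \eqref{duh} with $N$ replaced by $N_1=2\widehat{VW}$. Let $\cD_W$ be the interior of the set of $v$ for which $\|e^{v\cdot y}W(t)\|_{L^2}$ is polynomially bounded. It is convex and contains $\cD_0$. By interpolation, the Schwartz seminorms of $e^{v\cdot y}W(t)$ are polynomially bounded for $v$ in compact subsets of $\cD_W$.

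Thus $N_1$ is holomorphic on the tube $\Omega$ over $\cD_W+\cD_0$, which contains $\Omega_0$. Over compact subsets of $\cD_W+\cD_0$, for every $k$,
\begin{equation}\label{N1}
|N_1(t,\zeta)|\le C_k(1+|t|)^{n_k}(1+|\zeta|)^{-k}.
\end{equation}
We extend $\hat W$ to $\Omega\setminus\cS$ by \eqref{duh}. In this section, regular means regular for $\hat W(0,\cdot)$. By \eqref{ode}, this gives an extension of $\hat W(t,\cdot)$ to the same neighborhood for every $t$.

Introduce the unit vectors $\va=(\frac12,\frac{\sqrt3}2,0)$ and $\vb=(\frac12,-\frac{\sqrt3}2,0)$. Writing $\zeta=X\va+Y\vb+(0,0,\zeta_3)$, we have the splitting into Airy symbols
\begin{equation}\label{airy}
2h=q(X)+q(Y),\qquad q(X)=X^3+(1+\zeta_3^2)X,\qquad 2\zeta_1=X+Y.
\end{equation}
On $\Omega_0\setminus\cS$ we have $\hat W(0,\cdot)=i\zeta_1(g_0-N(0,\cdot))$. So by Proposition \ref{P:pole},
\begin{equation}\label{iareg}
\text{the point }i\va\text{ is regular.}
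\end{equation}
Let $\cZ$ be the tube over the ray $\{r\va:r\ge0\}$.

\begin{lemma}[Duhamel estimate]\label{L:div}
Let $0<\delta\le\frac12$ and $n\ge1$. Suppose that the ball $B(\zeta,\delta)\subset\Omega$ consists of regular points, and that $|N_1(t,\cdot)|\le\Theta(1+|t|)^n$ on it for all $t$. Then
$$
|\hat W(t,\zeta)|\le C\,\Theta(1+|t|)^n,
$$
where $C=C(\zeta,\delta,n)$ is locally bounded in $\zeta$. If $\zeta\in\cZ$, $|\zeta|$ exceeds an absolute constant, and $n\le L|\zeta|$, then one can take $C=C(\delta,L)/|\zeta|$.
\end{lemma}

\begin{proof}
For $\lambda>0$,
$$
\int_0^\infty e^{-\lambda s}(1+s)^nds\le\frac2\lambda\max\Big(1,\frac{2n}\lambda\Big)^n.
$$
Use this in \eqref{duh} at the points of the ball outside the null set $\cS$. The sub-mean value inequality then gives
$$
\log|\hat W(t,\zeta)|\le\log\big(2(1+|\zeta|)\Theta(1+|t|)^n\big)+\operatorname*{avg}_{B(\zeta,\delta)}\Big[\log\frac1{|\im h|}+n\log_+\frac{2n}{|\im h|}\Big].
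$$
The average is locally bounded in $\zeta$, since $\im h$ is a nonzero polynomial on $\R^6$.

The gradient of $\zeta_1\,\zeta\cdot\zeta$ vanishes only where $\zeta_1=0=\zeta\cdot\zeta$. On the closed cone $\cZ$, the condition $\zeta_1=0$ forces $\zeta$ to be real, so the only such point is $0$. By homogeneity, $|\nabla h|\gtrsim|\zeta|^2$ for large $\zeta\in\cZ$. The second derivatives of $h$ are $O(|\zeta|)$. So in some fixed direction of $\R^6$, the derivative of $\im h$ is $\gtrsim|\zeta|^2$ on the whole ball. It follows that for every function $\Phi\ge0$,
$$
\operatorname*{avg}_{B(\zeta,\delta)}\Phi(|\im h|)\le C_\delta|\zeta|^{-2}\int_0^\infty\Phi(\lambda)\,d\lambda .
$$
Apply this to $\log_+(|\zeta|^2/\lambda)$ and to $n\log_+(2n/\lambda)$. The average above is then at most $-2\log|\zeta|+C_\delta(1+2L^2)$.
\end{proof}

\begin{proposition}\label{P:ray}
The set $\cD_W$ contains $r\va$ for all $r\ge0$.
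\end{proposition}

\begin{proof}
Suppose that $r\va\in\cD_W$ for $0\le r<R$. This is true for $R=1$, since these points lie in $\cD_0$. We prove the same with $R_1=R+\frac12$ in place of $R$. The set
$$
\cZ_1=\{\zeta:\ X=p+ir,\ \ 0\le r\le R_1,\ \ p,Y,\zeta_3\in\R\}
$$
lies in $\Omega$, together with a uniform neighborhood. On it,
\begin{equation}\label{ellipse}
2\im h=r(1+3p^2+\zeta_3^2-r^2).
\end{equation}

\smallskip
\noindent\textbf{1. All points of $\cZ_1$ are regular.} By \eqref{ellipse}, we only need to consider points with $r^2=1+3p^2+\zeta_3^2$. Let $\omega\in\R$ be the value of $h$ at such a point. Contract $(p,\zeta_3)$ linearly to $0$, keeping this relation for $r$, and let $Y$ be the unique real solution of $h=\omega$. This path stays in $\cZ_1$, has $\im\zeta_1\ge\frac12$, and ends at a point with $X=i$, $\zeta_3=0$. If $\omega=0$, that point is $i\va$, and we use \eqref{iareg} and Lemma \ref{L:path}.

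If $\omega\ne0$, continue with $\zeta_3=0$ and $X=i\tau$, where $\tau$ decreases from $1$ to $0$. Let $Y$ be the continuous solution of
$$
Y^3+Y=2\omega-i\tau(1-\tau^2).
$$
It exists because the critical values of $Y^3+Y$ are purely imaginary. Write $Y=Y_1-iY_2$. Then $Y_1\ne0$, because $\omega\ne0$, and
$$
Y_2(1+3Y_1^2-Y_2^2)=\tau(1-\tau^2)\in\Big[0,\frac2{3\sqrt3}\Big].
$$
Initially $Y_2=0$, and this relation prevents $|Y_2|$ from reaching $1/\sqrt3$. So $|\im\zeta|\le1+1/\sqrt3<\sqrt3$, and the path stays in $\Omega_0$. At $\tau=0$ we have $Y_2=0$, so the path ends at a real point. Lemma \ref{L:path} applies, since $h\ne0$ implies $\zeta_1\ne0$.

\smallskip
\noindent\textbf{2. Bounds on $\cZ_1$.} We claim that for some $C$ and $n$,
\begin{equation}\label{Wbound}
|\hat W(t,\zeta)|\le C(1+|t|)^n(1+|\zeta|)^{-4}\qquad\text{on }\cZ_1 .
\end{equation}
For $r\le\frac12$ this is known. For $r\ge\frac12$ and $3p^2+\zeta_3^2\ge R_1^2+3$, we have $\im h\ge1$, and \eqref{Wbound} follows from \eqref{duh} and \eqref{N1}. In the remaining region $X$ and $\zeta_3$ are bounded. By Lemma \ref{L:div} and \eqref{N1}, it suffices to find one $\delta>0$ such that all balls of radius $\delta$ centered in this region consist of regular points.

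Take $\delta$ small, and consider a point of $\cS$ in such a ball, with $|Y|$ large in terms of $\delta$. Contract $(X,\zeta_3)$ linearly to $0$, and vary $Y$ so that $h$ stays constant. By \eqref{airy} and the implicit function theorem, $Y$ moves by $O(1/|Y|)$. The path stays within distance $O(\delta)$ of $\cZ_1$, and $\zeta_1\ne0$ on it. Its last point has imaginary part $O(\delta)$, so it is regular. Lemma \ref{L:path} shows that its first point is regular. For bounded $Y$, we use Step 1 and compactness, reducing $\delta$ if necessary. This proves \eqref{Wbound}.

Shifting the contour in $X$ and using Plancherel's theorem, we see that $\|e^{R_1\va\cdot y}W(t)\|_{L^2}$ is polynomially bounded. Since $0\in\cD_W$, convexity gives $r\va\in\cD_W$ for $0\le r<R_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Liou}]
The open convex set $\cD_W$ contains the ray $\{r\va:r\ge0\}$ and the ball $|v|<\sqrt3/2$, so it contains their sum. By Proposition \ref{P:pole}, there is $n_0\ge1$ with
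$$
\|\hat V(t,\cdot+iv)\|_{L^1(\R^3)}\le C(1+|t|)^{n_0}\qquad\text{for }|v|\le\tfrac34 .
$$
Fix a large $r_0$ and put $r_k=r_0+k/4$. Define
$$
A_k=\sup_{t\in\R,\ \xi\in\R^3}(1+|t|)^{-n_1-kn_0}\,|\hat W(t,\xi+ir_k\va)|,
$$
where $n_1\ge0$ is chosen so that $A_0<\infty$. Write $N_1$ as a convolution of $\hat W(t,\cdot+ir_k\va)$ and $\hat V$. This gives
$$
|N_1(t,\zeta)|\le CA_k(1+|t|)^{n_1+(k+1)n_0}\qquad\text{for }|\im\zeta-r_{k+1}\va|\le\tfrac12 .
$$
The exponent is at most $Lr_{k+1}$ with $L$ independent of $k$. Lemma \ref{L:div} with $\delta=\frac12$ yields $A_{k+1}\le CA_k/r_{k+1}$. Hence $A_k\le C^kA_0/k!$.

Fix $t$ and $f\in C_c^\infty(\R^3)$. The Fourier transform of $e^{-r_k\va\cdot y}f$ has $L^1$ norm at most $C_f^{k+1}$. By Parseval's identity,
$$
|(W(t),f)|=|(e^{r_k\va\cdot y}W(t),e^{-r_k\va\cdot y}f)|\le C_f^{k+1}(1+|t|)^{n_1+kn_0}A_k\to0\quad\text{as }k\to\infty.
$$
So $W=0$, and $V$ is an $H^1$ solution of $-\Delta V+V=V^2$. Then $V=(1-\Delta)^{-1}V^2$ is zero or positive. In the second case it is a translate of $Q$.
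\end{proof}

\section{Soliton resolution for the 3d ZK equation}\label{S:res}

Let $u$ be a symmetric solution. We first show that its limit profiles do not radiate.

\begin{proposition}\label{P:profile}
Let $t_n\to+\infty$ and $a_n/t_n\to c\in(0,\infty)$. Suppose that $u_n=u(t_n+\cdot,a_n\ve_1+\cdot)$ converges to $U$ in $C_{loc}(\R;L^2_{loc})$. Then $U$ satisfies \eqref{nonrad}.
\end{proposition}

\begin{proof}
In Steps 1 and 2, $T_n$ is any sequence with $T_n\to\infty$ and $T_n/t_n\to0$. These steps also apply to any subsequence of $u_n$.

\smallskip
\noindent\textbf{1. Comparison with large times.} Let $\ell=\cG_\infty(c)$, $I=(c/2,3c/2)$, and
$$
\Phi_n(t,a)=\int_a^\infty(\se+c\,\sm)[u_n](t,x_1)\,dx_1 .
$$
We claim that for $0\le\chi\in C_c^\infty(I)$,
\begin{equation}\label{squeeze}
\begin{aligned}
\liminf_{n\to\infty}\int\chi(\beta)\,\Phi_n(T_n,\beta T_n)\,d\beta&\ge\int\chi(\beta)\big(\ell-C|\beta-c|\big)d\beta,\\
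\limsup_{n\to\infty}\int\chi(\beta)\,\Phi_n(-T_n,-\beta T_n)\,d\beta&\le\int\chi(\beta)\big(\ell+C|\beta-c|\big)d\beta .
\end{aligned}
\end{equation}
In the original variables, the points $\pm(t_n/2,\beta t_n/2)$ have slopes $x_1/t$ tending to $(2c+\beta)/3$ and $2c-\beta$. So by Corollary \ref{C:macro}, the functions $\Phi_n(\pm t_n/2,\pm\beta t_n/2)$ converge in $L^1(I)$ to limits of the form $\ell+O(|\beta-c|)$. For $T>0$,
\begin{align*}
\cG[u_n](T,\beta)&=\Phi_n(T,\beta T)+O(|\beta-c|),\\
\cG[\check u_n](T,\beta)&=6E[u]+cM[u]-\Phi_n(-T,-\beta T)+O(|\beta-c|).
\end{align*}
Thus \eqref{squeeze} follows from Proposition \ref{P:mono}, applied to $u_n$ and to $\check u_n$ at the times $T_n\le t_n/2$.

\smallskip
\noindent\textbf{2. Vanishing of the flux.} Let $0\le\varphi\in C_c^\infty(\R)$ with $\int\varphi=1$, and put
$$
F_n(t)=\int\varphi(y)\,\Phi_n(t,ct+yT_n)\,dy.
$$
For large $K$, apply \eqref{squeeze} with $KT_n$ in place of $T_n$ and $\beta=c\pm y/K$. We get
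$$
\limsup_{n\to\infty}\big(F_n(-KT_n)-F_n(KT_n)\big)\le C_\varphi/K .
$$
By Lemma \ref{L:laws},
$$
F_n'(t)\le-\frac1{T_n}\int\varphi\Big(\frac{x_1-ct}{T_n}\Big)\sd_c\,dx_1+CT_n^{-3}.
$$
Using \eqref{dlow} near the endpoints, as in Lemma \ref{L:one}, we obtain $\int_{|s|<K}\varphi(y-cs)\,d\bar\sd_c\le C_\varphi/K$. Since $\bar\sd_c\ge0$, letting $K\to\infty$ shows that $\bar\sd_c=0$ on $\R^2$. By Proposition \ref{P:avg}, $\bar\sj=c\bar\sm$ and $\bar\so=0$.

The first identity and \eqref{mass} give, for $\chi\in C_c^\infty(\R)$,
\begin{equation}\label{along}
\int\chi\Big(\frac{x_1\mp cT_n}{T_n}\Big)u_n(\pm T_n)^2-\int\chi\Big(\frac{x_1}{T_n}\Big)u_n(0)^2\to0 .
\end{equation}
If $\phi\in C_c^\infty(\R^3)$ vanishes near the $x_1$-axis, the functions $s\mapsto\int\phi(x/T_n)u_n(sT_n)^2$ are uniformly Lipschitz by \eqref{mass}. They tend to zero weakly, because $\bar\so=0$. Hence
\begin{equation}\label{off}
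\int\phi(x/T_n)\,u_n(\pm T_n)^2\to0 .
\end{equation}

\smallskip
\noindent\textbf{3. Passage to $U$.} Suppose that \eqref{nonrad} fails as $t\to+\infty$; the other case is the same. By Lemma \ref{L:far}, there exist $\ep,K>0$ and $T_k\to\infty$ such that $U(T_k)$ has mass at least $2\ep$ in
$$
B_k=\{x:\ |x-cT_k\ve_1|>\ep T_k,\ |x|<KT_k\}.
$$
Along a subsequence, $\sm[u_n](0,x_1)\,dx_1$ converges vaguely to a finite measure. We can therefore choose $n_k\to\infty$ so fast that $T_k/t_{n_k}\to0$, that $u_{n_k}(T_k)$ has mass at least $\ep$ in $B_k$, and that the mass of $u_{n_k}(0)$ in $\sqrt{T_k}\le|x_1|\le T_k^2$ tends to zero.

Apply Step 2 to $u_{n_k}$ and $T_k$. By \eqref{along} with $0\notin\supp\chi$, the mass of $u_{n_k}(T_k)$ in $B_k\cap\{|x_1-cT_k|>\ep T_k/2\}$ tends to zero. By \eqref{off}, so does its mass in $B_k\cap\{|x'|>\ep T_k/2\}$. These two sets cover $B_k$, a contradiction.
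\end{proof}

We also need the profile decomposition \cite{HKe}. A bounded sequence $v_n$ in $H^1(\R^3)$ has a subsequence of the form
$$
v_n=\sum_{j\le k}f_j(\cdot-x_{j,n})+r_{k,n}\qquad\text{for every }k.
$$
Here $f_j$ is the weak limit of $v_n(\cdot+x_{j,n})$, and $|x_{i,n}-x_{j,n}|\to\infty$ for $i\ne j$. The quantities $\|v_n\|_{L^2}^2$ and $\|\nabla v_n\|_{L^2}^2$ split into the contributions of the terms, up to $o(1)$. Finally, $\lim_k\limsup_n\|r_{k,n}\|_{L^3}=0$.

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\mathcal C$ and $m_c$ be as in Corollary \ref{C:macro}. Let $\theta\in C_c^\infty(0,\infty)$ with $0\le\theta\le1$, and put $v(t)=\theta(x_1/t)u(t)$.

\smallskip
\noindent\textbf{1. Away from $\mathcal C$.} Suppose that $\supp\theta\cap\mathcal C=\emptyset$. By \eqref{macro}, $u(t)$ tends to zero on $\{x_1/t\in\supp\theta\}$ in $L^2$, hence in $L^3$. Also $\int\theta^2\se\,dx_1\to0$. So $v(t)\to0$ in $H^1$.

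\smallskip
\noindent\textbf{2. Near a point of $\mathcal C$.} Suppose that $\supp\theta\cap\mathcal C=\{c\}$ and that $\theta=1$ near $c$. By \eqref{macro} and Step 1,
\begin{equation}\label{cluster}
M[v(t)]\to m_c,\qquad6E[v(t)]+cM[v(t)]\to0 .
\end{equation}
Let $t_n\to+\infty$ and decompose $v(t_n)$ into profiles. For a nonzero profile, $x_{j,n}'$ is bounded by symmetry. So we may take $x_{j,n}=a_{j,n}\ve_1$, and $a_{j,n}/t_n\to c$ by Step 1. By compactness of $\cK$, the profile is the value at $t=0$ of a limit $U$ as in Proposition \ref{P:profile}. By Theorem \ref{T:Liou}, it is a translate of $Q_c$. It is symmetric, so after adjusting $a_{j,n}$ it equals $Q_c$.

Hence there is a finite number $k$ of nonzero profiles, and the remainder $r_n$ tends to zero in $L^3$. By \eqref{Qc}, the solitons contribute nothing to $6E+cM$. So \eqref{cluster} gives
$$
3\|\nabla r_n\|_{L^2}^2+c\|r_n\|_{L^2}^2\to0,\qquad m_c=kM[Q_c].
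$$
In particular, $k$ does not depend on the sequence $t_n$. It follows that, as $t\to+\infty$,
$$
\inf_{a\in\R^k}\Big\{\Big\|v(t)-\sum_{j=1}^kQ_c(\cdot-a_j\ve_1)\Big\|_{H^1}+\sum_{i\ne j}\frac1{|a_i-a_j|}+\sum_{j=1}^k\Big|\frac{a_j}t-c\Big|\Big\}\to0 .
$$
We choose the $k$ positions with speed $c$ so that they attain this infimum up to $1/t$.

\smallskip
\noindent\textbf{3. The resolution.} List each $c\in\mathcal C$ with its multiplicity $k$. Since $\sum m_c\le M[u_0]$, we obtain the first inequality in \eqref{budget}. By \eqref{Qc}, it gives $\sum c_j^{1/2}<\infty$. So the speeds can be ordered as in Definition \ref{D:res}.

Let $\beta>0$, $\beta\notin\mathcal C$, and let $K$ be larger than $\beta$ and all the speeds. Cover $[\beta,K]$ by finitely many open intervals, on each of which one of the cutoffs from Steps 1 and 2 equals $1$. This proves the convergence \eqref{res} in the region $\beta t<x_1<Kt$. Lemma \ref{L:far} controls the region $x_1>Kt$, and we let $K\to\infty$.

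\smallskip
\noindent\textbf{4. The energy inequality.} Let $\chi\in C_c^\infty(\R)$ with $0\le\chi\le1$ and $\chi=1$ on $[-K,K]$. Put $\phi(y)=\int_0^y\chi$. Then $\phi$ is bounded and $\phi(y)\le\max(y,0)$. By \eqref{mass}, \eqref{macro} and Lemma \ref{L:far}, as $T\to\infty$,
$$
\frac1T\int_0^T\!\!\int\chi\Big(\frac{x_1}T\Big)\sj\,dx_1dt=\int\phi\Big(\frac{x_1}T\Big)\sm(T)\,dx_1+o(1)\le\sum_{c\in\mathcal C}c\,m_c+o(1).
$$
Proposition \ref{P:avg} with $u_n=u$ gives $\bar\se+\bar\sj\ge0$. Hence
$$
\liminf_{T\to\infty}\frac1T\int_0^T\!\!\int\chi\Big(\frac{x_1}T\Big)\se\,dx_1dt\ge-\sum_{c\in\mathcal C}c\,m_c=6\sum_jE[Q_{c_j}].
$$
By Lemma \ref{L:far}, for $0\le t\le T$,
$$
\int\Big(1-\chi\Big(\frac{x_1}T\Big)\Big)\se\,dx_1\ge-2\int_{|x_1|>KT}|u|^3\ge-CK^{-1/2}-o(1).
$$
Adding the last two inequalities and letting $K\to\infty$, we obtain the second inequality in \eqref{budget}.
\end{proof}

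\begin{thebibliography}{99}

\bibitem{deB} A. de Bouard, \emph{Stability and instability of some nonlinear dispersive solitary waves in higher dimension}, Proc. Roy. Soc. Edinburgh Sect. A 126 (1996).

\bibitem{CMPS} R. C\^ote, C. Mu\~noz, D. Pilod and G. Simpson, \emph{Asymptotic stability of high-dimensional Zakharov-Kuznetsov solitons}, Arch. Ration. Mech. Anal. 220 (2016).

\bibitem{Do} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, mass-critical generalized KdV equation}, Ann. PDE 3 (2017).

\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013).

\bibitem{ES} W. Eckhaus and P. Schuur, \emph{The emergence of solitons of the Korteweg-de Vries equation from arbitrary initial conditions}, Math. Methods Appl. Sci. 5 (1983).

\bibitem{FHR} L. G. Farah, J. Holmer and S. Roudenko, \emph{Instability of solitons in the 2d cubic Zakharov-Kuznetsov equation}, arXiv:1711.05907.

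\bibitem{FHRY} L. G. Farah, J. Holmer, S. Roudenko and K. Yang, \emph{Asymptotic stability of solitary waves of the 3D quadratic Zakharov-Kuznetsov equation}, Amer. J. Math. 145 (2023).

\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg, \emph{Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$}, Adv. Math. Suppl. Stud. 7A (1981).

\bibitem{Gr} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990).

\bibitem{GH} A. Gr\"unrock and S. Herr, \emph{The Fourier restriction norm method for the Zakharov-Kuznetsov equation}, Discrete Contin. Dyn. Syst. 34 (2014).

\bibitem{HT} N. Hanges and F. Treves, \emph{Propagation of holomorphic extendability of CR functions}, Math. Ann. 263 (1983).

\bibitem{HK} S. Herr and S. Kinoshita, \emph{Subcritical well-posedness results for the Zakharov-Kuznetsov equation in dimension three and higher}, Ann. Inst. Fourier 73 (2023), arXiv:2001.09047.

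\bibitem{HKe} T. Hmidi and S. Keraani, \emph{Blowup theory for the critical nonlinear Schr\"odinger equations revisited}, Int. Math. Res. Not. (2005).

\bibitem{Ho} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case}, Ann. PDE 9 (2023).

\bibitem{KRS} C. Klein, S. Roudenko and N. Stoilov, \emph{Numerical study of soliton stability, resolution and interactions in the 3D Zakharov-Kuznetsov equation}, Phys. D 423 (2021).

\bibitem{KV} P. Kuchment and B. Vainberg, \emph{On absence of embedded eigenvalues for Schr\"odinger operators with perturbed periodic potentials}, Comm. Partial Differential Equations 25 (2000).

\bibitem{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Ration. Mech. Anal. 105 (1989).

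\bibitem{LLS} D. Lannes, F. Linares and J.-C. Saut, \emph{The Cauchy problem for the Euler-Poisson system and derivation of the Zakharov-Kuznetsov equation}, Progr. Nonlinear Differential Equations Appl. 84 (2013).

\bibitem{LM} C. Laurent and Y. Martel, \emph{Smoothness and exponential decay of $L^2$-compact solutions of the generalized KdV equations}, Comm. Partial Differential Equations 28 (2003).

\bibitem{MM1} Y. Martel and F. Merle, \emph{A Liouville theorem for the critical generalized Korteweg-de Vries equation}, J. Math. Pures Appl. 79 (2000).

\bibitem{MM2} Y. Martel and F. Merle, \emph{Instability of solitons for the critical generalized Korteweg-de Vries equation}, Geom. Funct. Anal. 11 (2001).

\bibitem{Me} J. Mecke, \emph{Station\"are zuf\"allige Ma{\ss}e auf lokalkompakten Abelschen Gruppen}, Z. Wahrsch. Verw. Gebiete 9 (1967).

\bibitem{MMPP} A. J. M\'endez, C. Mu\~noz, F. Poblete and J. C. Pozo, \emph{On local energy decay for large solutions of the Zakharov-Kuznetsov equation}, Comm. Partial Differential Equations 46 (2021).

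\bibitem{MP} L. Molinet and D. Pilod, \emph{Bilinear Strichartz estimates for the Zakharov-Kuznetsov equation and applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015).

\bibitem{PV} D. Pilod and F. Valet, \emph{Asymptotic stability of a finite sum of solitary waves for the Zakharov-Kuznetsov equation}, Nonlinearity 37 (2024).

\bibitem{Tao} T. Tao, \emph{Two remarks on the generalised Korteweg-de Vries equation}, Discrete Contin. Dyn. Syst. 18 (2007).

\bibitem{TF} S. K. Turitsyn and G. E. Fal'kovich, \emph{Stability of magnetoelastic solitons and self-focusing of sound in antiferromagnets}, Sov. Phys. JETP 62 (1985).

\bibitem{ZK} V. E. Zakharov and E. A. Kuznetsov, \emph{On three dimensional solitons}, Sov. Phys. JETP 39 (1974).

\end{thebibliography}

\end{document}
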